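# Closed Surfaces of Every Large Genus with Prescribed, Asymptotically Constant Mean Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Yau's problem of finding a closed surface of given genus in $\mathbb R^3$ whose mean curvature is a given function $H$. Among smooth positive functions with a positive limit at infinity, we show that a Whitney-open and dense set admits closed immersed solutions of every sufficiently large genus. We assume no symmetry, no rate of convergence, no bound on $\nabla H$ and no sign for $H-H_\infty$. The proof rests on a gluing theorem: a nondegenerate closed surface of mean curvature $\frac{a-b}{a+b}H$ is the limit, with multiplicity $a+b$, of closed immersed surfaces of mean curvature $H$.

## 1. Introduction

**Notations.** Surfaces are oriented and $H_\Sigma=\operatorname{div}_\Sigma\nu_\Sigma$, so the unit sphere has mean curvature $2$. The letters $C,c$ stand for positive constants independent of the small parameter $\varepsilon$ and of the positions of the necks. We put $\Lambda=|\log\varepsilon|$, and write $X\lessapprox Y$ or $X=\widetilde O(Y)$ if $|X|\le\Lambda^CY$ for all small $\varepsilon$. The symbol $o(\cdot)$ refers to $\varepsilon\to0$, and $X^+=\max\{X,0\}$. Finally, $\mathcal H$ is the set of smooth functions $H:\mathbb R^3\to(0,\infty)$ having a limit $H_\infty\in(0,\infty)$ at infinity.

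### 1.1. Motivation

Problem 59 in Yau's list [19] asks for reasonable conditions on a function $H$ on $\mathbb R^3$ under which some closed surface $\Sigma$ of prescribed genus satisfies
$$H_\Sigma=H|_\Sigma. \tag{1.1}$$
For constant $H$, immersed solutions of positive genus were found by Wente [17] and Kapouleas [8]. For variable $H$ there are obstructions: for instance, an embedded solution $\partial\Omega$ must satisfy $\int_\Omega\nabla H=0$. Treibergs and Wei [16] obtained embedded spheres under barrier and radial monotonicity conditions.

Much of the later work concerns asymptotically constant functions. Here the functional $|\partial\Omega|-\int_\Omega H$ loses compactness through round bubbles escaping to infinity. Caldiroli and Musina [3, 4, 5] found branched immersed spheres under global or perturbative hypotheses on $H$. The two results closest to our question are the following.

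**Theorem 1.1.**

1. *(Mazurowski [12].) Let $H$ converge smoothly to $H_\infty>0$, satisfy $|x\cdot\nabla H|<\sigma H$ near infinity for some $\sigma<1$, and be admissible for the min-max theory of Zhou and Zhu [20]. If the mountain pass level of $H$ is strictly below that of $H_\infty$, then (1.1) has a closed almost embedded solution.*
2. *(Caldiroli and Musso [6].) Let $H\in C^2$ be radial, with $H=1+A|x|^{-\gamma}+O(|x|^{-\gamma-\beta})$ and $H''=O(|x|^{-\gamma-2})$, where $A<0$, $0<\gamma<2$ and $\beta>0$. Then (1.1) is solved by infinitely many embedded tori.*

The first result does not control the genus, and its energy hypothesis fails whenever $H\le H_\infty$. The second requires symmetry and a precise expansion. This leaves the question of what convergence at infinity alone can give.

### 1.2. Our results

Our main theorem solves Yau's problem in large genus for generic $H\in\mathcal H$.

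**Theorem 1.2.** *There is a set $\mathcal O\subset\mathcal H$, open and dense in the Whitney $C^\infty$ topology, with the following property. For each $H\in\mathcal O$ and every sufficiently large integer $g$, equation (1.1) has a smooth, closed, connected, immersed solution of genus $g$. These solutions lie in a fixed ball and have bounded area.*

*Moreover, for every $H\in\mathcal H$ there is $\psi\in C_c^\infty(\mathbb R^3)$ such that $H+s\psi\in\mathcal O$ for all small $s\ne0$. The support of $\psi$ can be taken in an arbitrarily small ball outside any given compact set.*

**Remark 1.1.** We do not prove that the conclusion holds for every $H\in\mathcal H$. We also make no claim about small genus or embeddedness.

We first solve (1.1) with $H$ replaced by a small multiple $\theta H$, and then remove the multiplier.

**Definition 1.1.** A closed connected embedded surface $S$ is a *$\theta H$-surface* if $H_S=\theta H$. It is *nondegenerate* if
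$$L=\Delta_S+|A|^2+\theta\,\partial_\nu H$$
has trivial kernel, where $A$ is the second fundamental form.

**Theorem 1.3.** *Let $a>b\ge1$ be coprime integers, $k=a+b$ and $\theta=(a-b)/k$. Let $H$ be smooth and positive, and let $S$ be a nondegenerate $\theta H$-surface of genus $g_S$. For every large integer $n$, equation (1.1) has a smooth, closed, connected, immersed solution $\Sigma_n$ of genus $n+k(g_S-1)+1$. As $n\to\infty$, we have $\Sigma_n\to S$ in Hausdorff distance and $|\Sigma_n|\to k|S|$.*

**Remark 1.2.** The surface $\Sigma_n$ consists of $a$ copies of $S$ and $b$ oppositely oriented copies, joined by $n$ catenoidal necks. Several earlier ideas enter.

- Constant mean curvature doublings of minimal surfaces appear in [14, 2, 11], and minimal stackings in [18].
- Modelling the sheets by linear solutions with logarithmic poles is Kapouleas' linearized doubling approach [9, 10].
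- Chu and Stern [7] place the necks of minimal doublings at critical points of a Coulomb-type energy.
- We match Cauchy data as in [13], use exponential weights as in [1], and adapt Lieb's separation argument for Coulomb gases, recorded in [15].

In our setting the base is not minimal, and several kinds of necks interact. We control their sizes by comparing configurations in which a few necks are moved.

## 2. Preliminaries

In Sections 2, 3 and 5 we fix the data of Theorem 1.3.

### 2.1. Sheets over the base surface

In the coordinates $(x,z)\mapsto x+z\nu(x)$ near $S$, the metric is $g_z+dz^2$ and the volume form is $J\,dz\wedge dA$, where $dA$ is the area form of $S$. Set
$$Q(x,z)=\int_0^zHJ\,dz',\qquad \mathcal A(\Sigma)=|\Sigma|-\int_\Sigma Q\,dA .$$
If a variation field $X$ is parallel to $\partial_z$ on $\partial\Sigma$, and $\mathbf m$ is the outer conormal, then
$$\delta\mathcal A=\int_\Sigma(H_\Sigma-H)\,X\cdot\nu_\Sigma+\int_{\partial\Sigma}X\cdot\mathbf m. \tag{2.1}$$
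For a graph $z=u(x)$ oriented upward ($+$) or downward ($-$), the integrand of $\mathcal A$ is
$$\begin{aligned}\mathcal L_\pm(u)&=J\sqrt{1+|du|^2_{g_u}}\mp Q\\&=1+(\theta\mp1)Hu+\tfrac12|\nabla u|^2-\tfrac12V_\pm u^2+O\big(|u|^3+|u||\nabla u|^2+|\nabla u|^4\big),\end{aligned}\tag{2.2}$$
where $V_\pm=|A|^2-H_S^2\pm(\partial_\nu H+HH_S)$. With $V=(aV_++bV_-)/k$ we have $L=\Delta+V$.

We use $k$ graphs $u=(u_1,\dots,u_k)$, with orientations $\sigma_j=+1$ for $j\le a$ and $\sigma_j=-1$ for $j>a$. Write $u=u^\perp+\bar u\mathbf 1$, where $\mathbf 1=(1,\dots,1)$ and $u^\perp\in W:=\mathbf 1^\perp$.

Divide $[0,ab]$ into $a$ intervals of length $b$, labelled $1,\dots,a$. Divide it also into $b$ intervals of length $a$, labelled $a+1,\dots,k$. A *type* is a pair $e=(j,j')$, with $j\le a<j'$, whose intervals overlap in a length $l_e>0$. Since $a$ and $b$ are coprime, the $k-1$ types are the edges of a tree on $\{1,\dots,k\}$. Hence the vectors $\omega_e=\mathbf e_j-\mathbf e_{j'}$ form a basis of $W$. They satisfy $|\omega_e|^2=2$ and $\omega_e\cdot\omega_{e'}\in\{0,1\}$ for $e\ne e'$. Moreover,
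$$F:=H(\sigma-\theta\mathbf 1)=\frac{2H}{k}\sum_el_e\omega_e,\qquad \omega_e\cdot F=2H. \tag{2.3}$$

### 2.2. Interaction between sheets

For large $n$ we introduce the scales
$$\varepsilon=n^{-1/3},\quad r=\varepsilon^2,\quad \ell=\varepsilon^{3/2},\quad d=\Lambda^{-2}\ell,\quad R=\Lambda\ell,\quad\bar\gamma=\Lambda\varepsilon^3 .$$
The necks will have waist of order $\varepsilon^3$, height of order $\bar\gamma$ and mean spacing of order $\ell$.

Fix a constant curvature metric conformal to that of $S$. Each $p\in S$ is the centre of an oriented conformal chart in which this metric is rotationally symmetric, and which is isometric at $p$ for the metric of $S$. The chart is unique up to rotation and can be chosen locally smoothly in $p$. Let $D_\rho(p)$ be the coordinate disc of radius $\rho$, let $B_\rho(p)$ be the geodesic ball in $S$, and let $\mu_p$ be the uniform probability measure on the coordinate circle $\partial D_r(p)$.

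Comparing averages over concentric circles gives
$$\Big|\int v\,d\mu_p-\frac1{|B|}\int_Bv\Big|\le C\sqrt\Lambda\,\|\nabla v\|_{L^2(B)} \tag{2.4}$$
when $B=S$, and also when $B=B_{5R}(x)$ and $p\in \overline{B_{4R}(x)}$.

A *neck* is a pair $q=(p,e)$ of a point and a type. We write $\omega_q=\omega_e$ and $\mu_q=\mu_p$, and define its *gap* by
$$\gamma_q(u)=\int\omega_q\cdot u\,d\mu_q .$$
Two necks are *adjacent* if they share a sheet, that is, if $\omega_q\cdot\omega_{q'}>0$. Fix a maximal $3R$-separated set $\{y_i\}\subset S$.

**Definition 2.1.** A finite family $P$ of necks is *admissible* if:

- (A1) distinct adjacent necks are at distance at least $d$;
- (A2) every $\overline{B_R(y_i)}$ contains a neck of every type.

Let $K\ge2$ be a constant, to be fixed in Section 3.3. For $\bar\gamma/(4K)\le\gamma\le4K\bar\gamma$, let $\tau(\gamma)$ be the smaller solution of $2\tau\operatorname{arccosh}(r/\tau)=\gamma$. It is the waist of the thin catenoid joining two coaxial circles of radius $r$ at distance $\gamma$. The derivative of the area of this catenoid with respect to $\gamma$ is $2\pi\tau$.

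Both $\tau'(\gamma)$ and $\tau(\gamma)/\gamma$ equal $(1+o(1))/(2\Lambda)$. We can therefore choose a smooth function $\Theta$ on $\mathbb R$ with $\Theta(0)=\Theta'(0)=0$, with $\Theta'=2\pi\tau$ on the above interval, and with
$$\begin{aligned}&3/\Lambda\le\Theta''\le4/\Lambda&&\text{on }[0,\infty),\\ &\Lambda^{-10}\le\Theta''\le4/\Lambda,\quad|\Theta'(\gamma)|\le\Lambda^{-10}(|\gamma|+\bar\gamma)&&\text{on }(-\infty,0].\end{aligned}\tag{2.5}$$

To fix the centre of a neck, take a smooth radial nonincreasing function $\chi$ on $\mathbb R^2$, equal to $1$ for $|y|\le5K$ and to $0$ for $|y|\ge6K$. In the chart at $p$, define an $\mathbb R^2$-valued form and function by
$$\Xi_p=z\,(\nabla\chi)(x/\varepsilon^3)\,dx_1\wedge dx_2,\qquad d\Xi_p=\Psi_p\,d\mathrm{vol}.$$
We write a pair of functions on $\partial D_r(p)$ as $u_\pm=z_0\pm\gamma/2+\varphi_\pm$ with $\int\varphi_\pm\,d\mu_p=0$, and put
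$$\eta=\big(z_0/\varepsilon,\ \gamma/\varepsilon^3,\ \varphi_\pm(r\,\cdot)/\varepsilon^3\big)\in\mathbb R^2\times C^{2,1/2}(\mathbb S^1)^2 .$$
The following lemma is proved in the Appendix.

**Lemma 2.1.** *Fix $N\ge2$ and let $\varepsilon$ be small. Suppose $\|\eta\|\le\Lambda^N$ and $\bar\gamma/(3K)\le\gamma\le3K\bar\gamma$. There are graphs $\mathcal D_\pm$ over $D_r(p)$ and an immersed annulus $\mathcal N$, of class $C^{2,1/2}$ and depending smoothly on $(p,\eta)$, with the following properties.*

1. *$\mathcal D_\pm$ has orientation $\pm$, boundary values $u_\pm$ and mean curvature $H$. It is the only such graph with gradient $\widetilde O(\varepsilon)$. Over $4K\varepsilon^3\le|x|\le r$, the annulus $\mathcal N$ consists of two graphs with orientations $\pm$ and boundary values $u_\pm$. Also $|\mathcal N|\le Cr^2$ and $|z|\lessapprox\varepsilon$ on $\mathcal N$.*
2. *We have $H_{\mathcal N}=H+\lambda\cdot\Psi_p$ for some $\lambda\in\mathbb R^2$, and $\int_{\mathcal N}\Xi_p=0$. The $2\times2$ matrix $\int_{\mathcal N}\partial_p\Xi_p$ is invertible.*
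3. *For a constant $c_\varepsilon$ independent of $(p,\eta)$,*
$$\mathcal R:=\mathcal A(\mathcal N)-\mathcal A(\mathcal D_+)-\mathcal A(\mathcal D_-)-\Theta(\gamma)-c_\varepsilon=\widetilde O(\varepsilon^7).$$
4. *The derivative of $\mathcal R$ in the boundary values is $\mathcal R'[v]=\int(g_+v_++g_-v_-)\,d\mu_p$, where*
$$\|g_\pm(r\,\cdot)\|_{C^{1,1/2}(\mathbb S^1)}\le\varepsilon^{15/4},\qquad\Big|\int(g_++g_-)\,d\mu_p\Big|\le\varepsilon^{23/4}.$$
*The first derivatives of these two quantities in $\eta$ satisfy the same bounds.*

We extend $\mathcal R$ to all gaps. Fix a smooth function $\beta:\mathbb R\to[1/(3K),3K]$ with bounded derivatives which is the identity on $[1/(2K),2K]$. For a neck $q=(p,(j,j'))$, let $\mathcal R_q(u)$ be the value of $\mathcal R$ at the boundary values of $(u_j,u_{j'})$, with $\gamma$ replaced by $\bar\gamma\beta(\gamma/\bar\gamma)$. The bounds in (3) and (4) persist up to a constant factor.

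## 3. Proof of Theorem 1.3

### 3.1. Sketch of the proof

Let $P$ be admissible. On sheet $j$, cut $S$ along the circles of the necks that meet this sheet. Let $|\cdot|_i$ be the $C^{i,1/2}$ norm at scale $r$,
$$|Y|_i=\sum_{m\le i}r^m\sup|\nabla^mY|+r^{i+1/2}[\nabla^iY]_{1/2},$$
maximized over the sheets and over the closures of the pieces. Let $\mathcal X_P$ be the space of continuous maps $u:S\to\mathbb R^k$ with finite norm
$$\|u\|=\varepsilon^{-3}\|u^\perp\|_\infty+\varepsilon^{-1}\|\bar u\|_\infty+\varepsilon^{-1}|\nabla u|_1 .$$
At each neck, $\eta$ is a linear function of $u$ with $\|\eta\|\le C\|u\|$. Define
$$\begin{aligned}\mathcal E_P(u)&=\int_S\Big(\tfrac12|\nabla u|^2-F\cdot u\Big)+\sum_{q\in P}\Theta(\gamma_q(u)),&&u\in H^1(S;W),\\ \mathcal G_P(u)&=\sum_j\int_S\big(\mathcal L_{\sigma_j}(u_j)-1\big)+\sum_{q\in P}\big[\Theta(\gamma_q(u))+\mathcal R_q(u)\big],&&u\in\mathcal X_P,\ \|u\|\lessapprox1.\end{aligned}$$
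The model functional $\mathcal E_P$ is strictly convex and coercive. Let $u_P$ be its minimizer and $E(P)$ its minimum.

**Proposition 3.1.** *For admissible $P$ we have $\|u_P\|\lessapprox1$. The functional $\mathcal G_P$ has exactly one critical point $\tilde u_P$ with $\|\tilde u_P-u_P\|\le1$. It depends smoothly on the positions of the necks, and $\|\tilde u_P-u_P\|\lessapprox\varepsilon^{1/4}$. Set $G(P)=\mathcal G_P(\tilde u_P)$. If $P$ and $P\cup\{q\}$ are both admissible, then*
$$\big|(G-E)(P\cup\{q\})-(G-E)(P)\big|\lessapprox\varepsilon^{25/4}. \tag{3.1}$$

Choose integers $m_e\ge n/k$ with $\sum_em_e=n$. Let $\mathcal P_n\subset S^n$ be the set of admissible families with $m_e$ necks of type $e$. It is compact, and it is nonempty because $R^{-2}\ll n\ll d^{-2}$. Hence $G$ attains a maximum on $\mathcal P_n$.

**Proposition 3.2.** *One can fix $K$ so that, for large $n$, every maximizer $P$ is an interior point of $\mathcal P_n$ and satisfies $\bar\gamma/K\le\gamma_q(u_P)\le K\bar\gamma$ for all $q\in P$.*

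*Proof of Theorem 1.3.* Let $P$ be a maximizer and let $P'$ be close to it. By the two propositions, all gaps of $\tilde u_{P'}$ lie in $(\bar\gamma/(2K),2K\bar\gamma)$, so the truncation $\beta$ has no effect.

Variations vanishing on the circles show that each sheet has mean curvature $H$ away from its circles. By Lemma 2.1(1), the two sheets of a neck $q$ coincide over its disc with $\mathcal D_\pm$. Replace these discs by the annulus $\mathcal N_q$, for every $q$. This gives a closed oriented surface $\Sigma(P')$ with
$$G(P')=\mathcal A(\Sigma(P'))-k|S|-nc_\varepsilon .$$

For a general variation, the boundary terms of the discs in (2.1) cancel against those in $\Theta+\mathcal R_q$. Hence, on each circle, the vertical components of the conormals of $\mathcal N_q$ and of the outer graph are opposite. For graphs with the same boundary values this means that the normal derivatives agree. So $\Sigma(P')$ is a $C^1$, piecewise $C^2$ immersed surface. Its mean curvature is $H$, apart from the terms $\lambda_q\cdot\Psi_p$ on the annuli.

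Now differentiate in the position $p$ of one neck $q$. Since $P$ is an interior maximum and all the constraints $\int_{\mathcal N}\Xi=0$ hold identically, (2.1) gives
$$0=\partial_pG(P)=-\lambda_q\cdot\int_{\mathcal N_q}\partial_p\Xi_p .$$
By Lemma 2.1(2), $\lambda_q=0$. Thus $\Sigma_n=\Sigma(P)$ solves (1.1), and it is smooth by elliptic regularity.

The surface is connected because the types form a tree, and its Euler characteristic is $k(2-2g_S)-2n$. Finally, $|\tilde u_P|+|\nabla\tilde u_P|\lessapprox\varepsilon$, and the annuli have total area $O(nr^2)=O(\varepsilon)$. This gives the stated convergence. ∎

It remains to prove the two propositions.

### 3.2. The first missing estimate

A *source* is a linear form
$$\Phi(v)=\sum_j\int_S(Y_j\cdot\nabla v_j+f_jv_j)+\sum_{q\in P}\alpha_q\gamma_q(v).$$
Its norm $\|\Phi\|_*$ is the infimum, over such representations, of
$$\varepsilon^{-3/2}|Y|_1+|f|_0+\varepsilon^{-1}\|\bar f\|_\infty+\varepsilon^{-3}\max_q|\alpha_q| .$$

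**Lemma 3.1.** *Let $P$ be admissible and $0\le\kappa_q\le1$. Suppose the necks with $\kappa_q\ge\Lambda^{-10}$ form an admissible family. Then the problem*
$$\int_S(\nabla u\cdot\nabla v-kV\bar u\bar v)+\sum_q\kappa_q\gamma_q(u)\gamma_q(v)=\Phi(v)\quad\text{for all }v\in H^1(S;\mathbb R^k) \tag{3.2}$$
*has a unique solution, and $\|u\|\lessapprox\|\Phi\|_*$.*

*Proof.* The problem splits into $-L\bar u=\bar f-\operatorname{div}\bar Y$ and a coercive problem for $w=u^\perp$. Since $L$ is invertible, there is a unique solution. It is continuous, because circle measures have continuous potentials. We may assume that $\Phi$ has a representation of size at most $1$.

*Step 1.* By the $W^{2,8}$ and $W^{1,8}$ estimates for $L$, the function $\bar u$ is the sum of a term with $C^1$ norm $O(\varepsilon)$ and a term with $C^{3/4}$ norm $O(\varepsilon^{3/2})$. So $\|\bar u\|_\infty\le C\varepsilon$, and $\bar u$ oscillates by $O(\varepsilon^3)$ on balls of radius $4r$.

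*Step 2.* Let $M=\|w\|_\infty=|w(x_0)|$. For a constant $C_0\ge1$, put
$$\phi=\exp\Big(-\frac{\operatorname{dist}(\cdot,x_0)}{\Lambda^{C_0}\ell}\Big),\qquad I=\int\phi|\nabla w|^2+\sum_{q=(p,e)}\phi(p)\kappa_q\gamma_q(w)^2 .$$
We have $\int\phi\lessapprox\ell^2$ and, by (A1), $\sum_q\phi(p)\lessapprox1$.

Every point is within $4R$ of a neck of each type with $\kappa_q\ge\Lambda^{-10}$. By (2.4), these necks control the mean of $w$ on the corresponding ball of radius $5R$. Applying Poincaré's inequality and summing over a cover of bounded overlap, we obtain
$$\int\phi|w|^2\le\Lambda^{C_1}\ell^2I,$$
with $C_1$ independent of $C_0$. Choose $C_0>C_1/2$. Then $\int|\nabla\phi||w||\nabla w|\le I/2$.

Test (3.2) with $\phi w$. Since $r/\ell=\varepsilon^{1/2}$, we have $|\gamma_q(\phi w)-\phi(p)\gamma_q(w)|\le C\varepsilon^{1/2}\phi(p)M$. It follows that
$$I\lessapprox\varepsilon^{1/2}M^2+\varepsilon^3I^{1/2}+\varepsilon^3M .$$
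On the other hand, the potential of each $\mu_p$ is $O(\Lambda)$. Green's representation on $B_\ell(x_0)$ therefore gives
$$M\lessapprox\ell^{-1}\|w\|_{L^2(B_\ell(x_0))}+\ell\|Y\|_\infty+\ell^2\|f\|_\infty+\sum_{p\in B_{2\ell}(x_0)}\big(|\alpha_q|+\kappa_q|\gamma_q(w)|\big)\lessapprox I^{1/2}+\varepsilon^3 .$$
Together these yield $M^2\lessapprox\varepsilon^{1/2}M^2+\varepsilon^3M+\varepsilon^6$. Hence $M\lessapprox\varepsilon^3$.

*Step 3.* Each $u_j$ now oscillates by $\widetilde O(r\varepsilon)$ on balls of radius $4r$, and solves
$$-\Delta u_j=V\bar u+f_j-\operatorname{div}Y_j+\sum_q\big(\alpha_q-\kappa_q\gamma_q(u)\big)(\omega_q)_j\,\mu_q .$$
Such a ball meets at most one circle of sheet $j$. The Schauder estimate for the transmission problem across a circle, at scale $r$, gives $|\nabla u|_1\lessapprox\varepsilon$. ∎

*Proof of Proposition 3.1.* The minimizer $u_P$ solves (3.2) with source $f=F$ and $\kappa_q=\int_0^1\Theta''(s\gamma_q(u_P))\,ds$. Since $\bar F=0$, Lemma 3.1 gives $\|u_P\|\lessapprox1$. We fix $N$ in Lemma 2.1 so that $\mathcal G_P$ is defined on the unit ball about $u_P$. Write
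$$\mathcal G_P(u)=\mathcal G^0_P(u)+\mathcal Z(u),\qquad \mathcal G^0_P(u)=\mathcal E_P(u^\perp)+\frac k2\int_S(|\nabla\bar u|^2-V\bar u^2).$$
We claim that on this ball the norm $\|\mathcal Z'\|_*$ and the Lipschitz constant of $\mathcal Z'$ are $\widetilde O(\varepsilon^{1/4})$. There are three contributions. In each case the stated bounds also hold for the derivative in $u$.

- The quadratic terms of (2.2) give $f_j=V\bar u-V_{\sigma_j}u_j$. Here $|f|_0\lessapprox\varepsilon$ and $\|\bar f\|_\infty\lessapprox\varepsilon^3$.
- The higher order terms of (2.2) give $|Y|_1+|f|_0\lessapprox\varepsilon^2$.
- For $\mathcal R_q$, put $\alpha_q=\frac12\int(g_+-g_-)\,d\mu_p$ and $m=\frac12\int(g_++g_-)\,d\mu_p$. On the coordinate disc $D_r(p)$ solve $\Delta h_\pm=m/(\pi r^2)$ with $2\pi r\,\partial_{|x|}h_\pm=g_\pm\mp\alpha_q$. Then
$$\mathcal R_q'[v]=\alpha_q\gamma_q(v)+\sum_\pm\int_{D_r(p)}\Big(\nabla h_\pm\cdot\nabla v_\pm+\frac m{\pi r^2}v_\pm\Big)dx .$$
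Lemma 2.1(4) gives $|Y|_1+|f|_0\le C\varepsilon^{7/4}$ and $|\alpha_q|\le C\varepsilon^{15/4}$. The discs on one sheet are disjoint, so the sum over $q$ obeys the same bounds.

This proves the claim.

For a source $\Phi$, let $T(\Phi)$ be the solution of $(\mathcal G^0_P)'(u)=\Phi$. It exists and is unique by convexity and the invertibility of $L$. The difference of two such solutions solves (3.2), with the $\kappa_q$ averages of $\Theta''$. So $T$ has Lipschitz constant $\widetilde O(1)$, and $T(0)=u_P$. Thus $u\mapsto T(-\mathcal Z'(u))$ is a contraction of the unit ball about $u_P$. Its fixed point is $\tilde u_P$, and $\|\tilde u_P-u_P\|\lessapprox\varepsilon^{1/4}$.

When the necks move, transport each $u_j$ by a smooth family of diffeomorphisms of $S$ which agree with the change of chart near the discs of sheet $j$. The Euler–Lagrange equation of $\mathcal G_P$ couples the sheets only through their values on the circles. It therefore becomes a smooth equation on a fixed Banach space, and its linearization is invertible by the estimates above. The implicit function theorem and uniqueness give smooth dependence. The same argument applies to $u_P$.

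To prove (3.1), multiply the terms belonging to $q$ in $\mathcal E_{P\cup\{q\}}$ and $\mathcal G_{P\cup\{q\}}$ by $s\in[0,1]$. Since $P$ is admissible, the preceding argument applies uniformly in $s$ and gives critical points $u_s$ and $\tilde u_s$. The derivative in $s$ of the difference of the critical values is
$$\Theta(\gamma_q(\tilde u_s))-\Theta(\gamma_q(u_s))+\mathcal R_q(\tilde u_s)=\widetilde O(\varepsilon^3\cdot\varepsilon^{13/4}+\varepsilon^7).$$
Integrating over $s$ completes the proof. ∎

### 3.3. The second missing estimate

In this subsection $C$ and $c$ do not depend on $K$, although the required smallness of $\varepsilon$ may. Let $P$ maximize $G$ on $\mathcal P_n$. Suppose $P'\in\mathcal P_n$ is obtained by moving a bounded number of necks, and the unmoved necks form an admissible family. Applying (3.1) repeatedly, we get
$$E(P')\le E(P)+\varepsilon^6. \tag{3.3}$$
Write
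$$u=u_P,\quad\gamma_q=\gamma_q(u),\quad t_q=\Theta'(\gamma_q),\quad U_e=\omega_e\cdot u,\quad\Gamma_e=\max_SU_e,\quad M=\|u\|_\infty .$$
The equation for $u$ is
$$\Delta u=\sum_qt_q\omega_q\mu_q-F. \tag{3.4}$$
Integrating it and using (2.3), we see that the mean of $t_q$ over the necks of any one type lies in $[c\varepsilon^3,C\varepsilon^3]$. Together with (2.5), this gives
$$\Gamma_e\ge c\bar\gamma,\qquad M\ge c\bar\gamma,\qquad t_q\ge-C\Lambda^{-10}M. \tag{3.5}$$

Let $\langle U_e\rangle_{x,\rho}$ be the mean of $U_e$ on $\partial D_\rho(x)$. With $y$ the coordinate centred at $x$, Jensen's formula reads
$$\langle U_e\rangle_{x,\rho}=U_e(x)+\frac1{2\pi}\sum_q(\omega_e\cdot\omega_q)\,t_q\int\log^+\frac\rho{|y|}\,d\mu_q(y)+O(\rho^2). \tag{3.6}$$
For $\rho\le10\ell$, only $O(\Lambda^4)$ necks contribute and each integral is $O(\Lambda)$. So the negative terms and the error add up to $o(M)$. Consequently
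$$\langle U_e\rangle_{x,\rho}\ge U_e(x)-o(M)\quad(\rho\le10\ell),\qquad\sum_{p\in B_{4\ell}(x)}|t_q|\le CM. \tag{3.7}$$

**Lemma 3.2.** *We have $M\le C\Gamma$, where $\Gamma=\max_e\Gamma_e$.*

*Proof.* Write $\mu_q=\varrho_q-\Delta h_q$, where $\varrho_q$ is the normalized coordinate area measure on $D_{d/3}(p)$. The function $h_q$ is radial, is supported in that disc, and satisfies $0\le h_q\le\Lambda$. Each point lies in at most $k$ of these discs.

The function $U_e+\sum_q(\omega_e\cdot\omega_q)t_qh_q$ is $\widetilde O(\ell^2)$ and has Laplacian $\widetilde O(1)$. Its gradient is therefore $\widetilde O(\ell)$. On the circle of a neck $q$ of type $e$ the added sum is constant, so $|U_e-\gamma_q|\lessapprox r\ell$ there. Since $t_q\gamma_q\ge0$, we get $t_qU_e\ge-\varepsilon^{25/4}$ on that circle.

By (2.3) and $H>0$, we have $F\cdot u\le C\Gamma-c|u|$. Hence the function $h=\frac12|u|^2-\varepsilon^{25/4}\sum_qh_q$ satisfies, in distributions,
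$$\Delta h\ge c|u|-C\Gamma-C\varepsilon^{25/4}d^{-2}\ge c|u|-C'\Gamma .$$
At a maximum point of $h$ we have $|u|\ge M/2$. Since $h$ cannot be strictly subharmonic near that point, $M\le C\Gamma$. ∎

Call $q\in P$ *removable* if $P\setminus\{q\}$ is admissible.

**Lemma 3.3.** *If $q$ is removable and has type $e$, then $\Gamma_e\le C\gamma_q^++o(M)$.*

*Proof.* In each $\overline{B_R(y_i)}$, mark one neck of each type from $P\setminus\{q\}$. A ball of radius $2\ell$ contains at most $k$ marked necks.

Let $U_e(x_0)=\Gamma_e$, and average over $x\in D_\ell(x_0)$. By (3.7), the nonnegative function $\Gamma_e-U_e$ has mean $o(M)$, and the sum of the $|t_i|$ over the necks in $B_d(x)$ has mean $O(\Lambda^{-4}M)$. The points within $d$ of a marked neck occupy a fraction $O(\Lambda^{-4})$ of the disc. We can thus choose $x$ so that $B_d(x)$ contains no marked neck and
$$U_e(x)\ge\Gamma_e-o(M),\qquad\sum_{i\text{ in }B_d(x)}|t_i|\le C\Lambda^{-4}M .$$

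Let $\mathcal I$ consist of $q$ and the necks in $B_d(x)$. By (A1), $|\mathcal I|\le C$. Move $q$ to $q_*=(x,e)$, and move the other necks of $\mathcal I$ to any positions compatible with (A1). This is possible because $nd^2\to0$. Inequality (3.3) applies to the new family $P'$. By (3.7), $\gamma_*:=\gamma_{q_*}(u)\ge\Gamma_e-o(M)$.

Put $v=u_{P'}-u$ and
$$\mathfrak b=\int|\nabla v|^2+\Lambda^{-10}\sum_{i\in P\setminus\mathcal I}\gamma_i(v)^2 .$$
The family $P\setminus\mathcal I$ has more than $\Lambda^{10}$ necks of each type. So (2.4) with $B=S$ gives $\gamma_i(v)^2\le C\Lambda\mathfrak b$ for a neck $i$ at any position. By (3.4), (2.5) and $\Theta\ge0$,
$$E(P')\ge E(P)+\tfrac12\mathfrak b-\sum_{i\in\mathcal I}\big[\Theta(\gamma_i)+t_i\gamma_i(v)\big]+\Theta\big(\gamma_*+\gamma_{q_*}(v)\big).$$
Combining this with (3.3), Young's inequality and $\Theta(\gamma_i)\le t_i\gamma_i$, we find
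$$\tfrac14\mathfrak b+\Theta\big(\gamma_*+\gamma_{q_*}(v)\big)\le\varepsilon^6+\sum_{i\in\mathcal I}\big(t_i\gamma_i+C\Lambda t_i^2\big)\le\frac{C(\gamma_q^+)^2+o(M^2)}\Lambda .$$
The left side is at least
$$\frac c\Lambda\Big[\gamma_{q_*}(v)^2+\big((\gamma_*+\gamma_{q_*}(v))^+\big)^2\Big]\ge\frac{c}{2\Lambda}(\gamma_*^+)^2 ,$$
and the lemma follows. ∎

*Proof of Proposition 3.2.* At most $CR^{-2}=o(n)$ necks are not removable. By (3.5) and the bound on the mean of $t_q$, each type has a removable neck with $t_q\le C\varepsilon^3+C\Lambda^{-10}M$. For this neck $\gamma_q^+\le C\bar\gamma+o(M)$. Lemmas 3.2 and 3.3 then give
$$M\le C\bar\gamma .$$

Let $w_e$ be the coefficient of $\omega_e$ in $u$. On a disc of radius $\rho\le R$ that meets no circle of type $e$, equation (3.4) gives $-\Delta w_e\ge c$. Hence $\rho^2\le CM\le C\Lambda\ell^2=o(R^2)$. So every open ball $B_R(y_i)$ contains at least two necks of each type. Thus (A2) is stable under small motions, and every neck is removable.

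Lemma 3.3 and (3.5) now give $c\bar\gamma\le\gamma_q\le C\bar\gamma$ for all $q$. We fix $K$ accordingly. In particular $c\varepsilon^3\le t_q\le C\varepsilon^3$, and by (3.7) a ball of radius $4\ell$ contains $O(\Lambda)$ necks.

It remains to show that (A1) is strict. Suppose $q=(p,e)$ has an adjacent neck within distance $2d$. Since $\Lambda d=o(\ell)$, there is $\rho\in[\ell,2\ell]$ such that $\partial D_\rho(p)$ stays at distance at least $2d$ from all necks. Subtract (3.6) at radius $r$ from (3.6) at radius $\rho$. All the $t_i$ are positive, so keeping only $q$ and its neighbour gives
$$\langle U_e\rangle_{p,\rho}-\gamma_q\ge\frac{t_q}\pi\log\frac\rho r+c\varepsilon^3\log\Lambda .$$
Choose $x\in\partial D_\rho(p)$ with $U_e(x)\ge\langle U_e\rangle_{p,\rho}$, and move $q$ to $q_*=(x,e)$. Then $\gamma_*:=\gamma_{q_*}(u)=U_e(x)+O(r^2)$.

Put $v=u_{P'}-u$ for the new family $P'$, and bound each $\Theta$ from below by its tangent line at the old gap. Since $|\omega_e|^2=2$,
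$$\begin{aligned}E(P')-E(P)&\ge t_q(\gamma_*-\gamma_q)+t_q\big(\gamma_{q_*}(v)-\gamma_q(v)\big)+\tfrac12\int|\nabla v|^2\\&\ge t_q(\gamma_*-\gamma_q)-t_q^2\,\|\mu_x-\mu_p\|^2_{\dot H^{-1}} .\end{aligned}$$
The Green function of $S$ is $-\frac1{2\pi}\log\operatorname{dist}+O(1)$, so
$$\|\mu_x-\mu_p\|_{\dot H^{-1}}^2=\frac1\pi\log\frac\rho r+O(1).$$
The two terms containing $\log(\rho/r)$ cancel, leaving $E(P')-E(P)\ge c\varepsilon^6\log\Lambda$. This contradicts (3.3). ∎

## 4. Proof of Theorem 1.2

We first find a base surface. The problem is a small perturbation of the round sphere, as in [4]. Since $\nabla H$ is not controlled, we use a flow in place of a finite-dimensional reduction.

**Lemma 4.1.** *Let $H\in\mathcal H$. For every large $\rho$ there is a $\theta H$-surface which is a sphere of diameter at least $\rho$, with $1\le\theta\rho H_\infty\le3$.*

*Proof.* Put $h(x)=H(\rho x)/H_\infty-1$. This function is bounded independently of $\rho$ and vanishes at infinity. As $\rho\to\infty$, it tends to $0$ uniformly outside each neighbourhood of the origin.

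Let $X\subset C^{1,1/2}(\mathbb S^2)$ be the subspace $L^2$-orthogonal to the coordinate functions, and let $\mathcal B$ be its closed ball of small radius $\delta$. For $(y,w)\in\mathbb R^3\times\mathcal B$, set
$$\Omega=\{y+s\xi:\ \xi\in\mathbb S^2,\ 0\le s<1+w(\xi)\},\qquad\mathcal V=\int_\Omega(1+h),$$
$$\mathcal J(y,w)=|\partial\Omega|-2\mathcal V+(\mathcal V-4\pi/3)^2 .$$
Let $\mathcal J_0(w)$ be the same functional with $h=0$. It is critical at $0$, with Hessian
$$\mathfrak a(w,w)=\int_{\mathbb S^2}(|\nabla w|^2-2w^2)+2\Big(\int_{\mathbb S^2}w\Big)^2 .$$
This form is equivalent to the squared $H^1$ norm on $X$. For small $\delta$ and $w\in\mathcal B$,
$$\mathcal J_0'(w)w\ge\tfrac12\mathfrak a(w,w),\qquad0\le\mathcal J_0(w)-\mathcal J_0(0)\le\mathfrak a(w,w). \tag{4.1}$$

Define $Z(y,w)\in X$ by $\mathfrak a(Z,\cdot)=\partial_w\mathcal J$. Schauder estimates and the embedding $W^{2,4}\subset C^{1,1/2}$ give
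$$\|Z-w\|_X\le C\delta^2+C\|h\|_{L^4(\partial\Omega)}+C\|h\|_{L^1(\Omega)}\le\delta/2,$$
uniformly in $(y,w)$, if $\delta$ is small and then $\rho$ is large. Consider the locally Lipschitz system
$$\dot y=-\nabla_y\mathcal J,\qquad\dot w=-Z=-w+(w-Z).$$
It preserves $\mathbb R^3\times\mathcal B$ and has $|\dot y|\le C$, so it is defined for all positive times. Along it, $\dot{\mathcal J}=-\mathcal Y$, where $\mathcal Y=|\nabla_y\mathcal J|^2+\mathfrak a(Z,Z)$.

The ball $\mathcal B$ is compact in the $C^1$ topology, and $\mathcal J$ and $\mathcal Y$ are continuous for this topology. The functional $\mathcal J$ is bounded. As $|y|\to\infty$, we have $\mathcal J\to\mathcal J_0$ and $\partial_w\mathcal J\to\mathcal J_0'$ in $H^{-1}$, uniformly on $\mathcal B$.

Suppose $\mathcal Y$ never vanishes. For each $T$, consider the map sending $y$ to the position $y(T)$ of the trajectory issuing from $(y,0)$. It is continuous and at bounded distance from the identity, so it is onto. Choose a trajectory with $y(T)=0$. At some time $t_T\le T$ it has $\mathcal Y\le C/T$. By compactness, $|y(t_T)|\to\infty$ as $T\to\infty$. Then (4.1) shows that $w(t_T)\to0$ in $H^1$ and that the value of $\mathcal J$ at time $t_T$ tends to $\mathcal J_0(0)$. Since $\mathcal J$ decreases along the flow,
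$$\min_{\mathcal B}\mathcal J(0,\cdot)\le\mathcal J_0(0)\le\liminf_{|y|\to\infty}\ \min_{\mathcal B}\mathcal J(y,\cdot).$$
So $\mathcal J$ attains its minimum on the invariant set $\mathbb R^3\times\mathcal B$, and $\mathcal Y=0$ there. This is a contradiction.

At a zero of $\mathcal Y$, the function $w$ weakly solves the Euler–Lagrange equation up to a linear function of $\xi$. Hence it is smooth. Translations of $\Omega$ correspond to the variations $\xi_i+O(\delta)$ of $w$, so $\nabla_y\mathcal J=0$ forces this linear function to vanish. Therefore
$$H_{\partial\Omega}=\big(2-2(\mathcal V-4\pi/3)\big)(1+h),$$
and the first factor lies in $[1,3]$. The surface $\rho\,\partial\Omega$ has the required properties. ∎

*Proof of Theorem 1.2.* Let $\mathcal O$ be the set of $H\in\mathcal H$ that admit a nondegenerate $\theta H$-surface for some $\theta\in(0,1)$. By the implicit function theorem, such a surface persists under small changes of $\theta$ and under changes of $H$ that are $C^3$-small near the surface. Hence $\mathcal O$ is open, and $\theta$ may be taken rational. Every rational in $(0,1)$ has the form $(a-b)/(a+b)$ with coprime $a>b\ge1$. Theorem 1.3 then gives solutions of every large genus, in a fixed ball and with bounded area.

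Now let $H\in\mathcal H$ be arbitrary. Take $S$ from Lemma 4.1, with $\rho$ so large that $\theta<1$ and $S$ has a point $x_0$ outside the given compact set. Put $\psi=z\zeta$, where $z$ is the signed distance to $S$ and $\zeta\ge0$ is a smooth cutoff supported in a small ball about $x_0$, with $\zeta(x_0)>0$.

Then $S$ is a $\theta(H+s\psi)$-surface, and its linearized operator is $L+s\theta\zeta$. By unique continuation, the form $\int_S\zeta v^2$ is positive definite on $\ker L$. So every zero eigenvalue of $L$ moves at first order in $s$, and $L+s\theta\zeta$ is invertible for small $s\ne0$. Thus $H+s\psi\in\mathcal O$. Since $\psi$ has compact support, $H+s\psi\to H$ in the Whitney topology. ∎

## 5. Appendix

Here we prove Lemma 2.1. We work on the larger set
$$\|\eta\|\le\Lambda^{N+1},\qquad\bar\gamma/(4K)\le\gamma\le4K\bar\gamma .$$
Call a function of $\eta$ *tame* if it and each of its derivatives in $\eta$ are $\widetilde O(1)$. Let $w_\pm$ be the harmonic extension of $\varphi_\pm(r\,\cdot)/\varepsilon^3$ to the unit disc, so that $w_\pm(0)=0$. In the region $|x|\le r$, $|z|\lessapprox\varepsilon$, the metric differs from $|dx|^2+dz^2$ by $\widetilde O(\varepsilon)$ and has bounded derivatives.

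**Step 1: the discs.** Write the graph as $z_0\pm\gamma/2+\varepsilon^3U(x/r)$. The equation becomes $\Delta U=\varepsilon\,\mathcal T(U,\eta)$ on the unit disc, where $\mathcal T$ and its derivatives are $\widetilde O(1)$ in $C^{1/2}$ for $\|U\|_{C^{2,1/2}}\lessapprox1$. The contraction principle gives a tame solution
$$U=w_\pm+\widetilde O(\varepsilon). \tag{5.1}$$
The difference of two solutions with small gradient solves a uniformly elliptic divergence form equation with bounded coefficients on $D_r(p)$. Since $r$ is small, it vanishes by Poincaré's inequality.

**Step 2: the annulus.** Put $(x,z-z_0)=\varepsilon^3(y,y_3)$ and $\rho=|y|$, and divide lengths by $\varepsilon^3$. Let $\tau_0=\tau(\gamma)/\varepsilon^3\in[1/(9K),3K]$. Consider the catenoid
$$(\tau_0\cosh s\,e^{i\vartheta},\ \tau_0s),\qquad\rho\le1/\varepsilon,$$
with normal $\nu=(-\operatorname{sech}s\,e^{i\vartheta},\tanh s)$. Here $|s|\le T$, where $T=\Lambda+O(1)$. We use Hölder norms in $(s,\vartheta)$, and identify the catenoids for different $\tau_0$ by a smooth family of diffeomorphisms that preserve $y$ for $\rho\ge4K$.

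Let $\mathbf n$ be a rotationally symmetric vector field with $\mathbf n\cdot\nu=1$ which is vertical for $\rho\ge4K$. Displace the catenoid by $\phi\mathbf n$, and let $\mathcal M(\phi)$ be $\rho^2$ times the difference between the mean curvature and $\varepsilon^3H$. If $\|\phi\|_{C^{2,1/2}}\lessapprox1$ and $\phi/\rho$ is small, then
$$\mathcal M(\phi)=-\mathbb L\phi+\rho\,\mathcal Q(\phi/\rho)+\varepsilon\,\mathcal T(\phi,\eta),\qquad\mathbb L=\partial_s^2+\partial_\vartheta^2+2\operatorname{sech}^2s .$$
Here $\mathcal Q$ is a uniformly smooth function of the $2$-jet that vanishes to second order, as one sees by rescaling locally by $\rho$. The term $\mathcal T$ and its derivatives are $\widetilde O(1)$, because the metric and $H$ change the equation by $\widetilde O(\varepsilon\rho^{-2}+\varepsilon^3)$ and $\rho\le1/\varepsilon$.

On the two ends put $\phi_0=\zeta(\rho)\tanh s\;w_\pm(\varepsilon y)$, where $\zeta=0$ for $\rho\le4K$ and $\zeta=1$ for $\rho\ge5K$. This gives the required boundary values. Locally $\phi_0=\widetilde O(\varepsilon\rho)$, and $\mathbb L\phi_0=\widetilde O(\varepsilon/\rho)$ because $w_\pm$ is harmonic. Hence
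$$\mathcal M(\phi_0)=\widetilde O(\varepsilon),\qquad\mathcal M'(\phi_0)=-\mathbb L+\widetilde O(\varepsilon).$$
The rescaled constraint $\int y_3\nabla\chi\,dy$ vanishes at $\phi=0$ by symmetry, so it is $\widetilde O(\varepsilon)$ at $\phi_0$.

Up to $\widetilde O(\varepsilon)$, the linearization of the equations in (2) is
$$(\phi,\lambda)\longmapsto\Big(-\mathbb L\phi-\lambda\cdot\rho^2\nabla\chi,\ \int\phi\,\rho^2\nabla\chi\,ds\,d\vartheta\Big),\qquad\phi|_{s=\pm T}=0,$$
with $\lambda$ rescaled. Its inverse has norm $\widetilde O(1)$, for the following reasons.

- On rotationally symmetric functions, the kernel of $\mathbb L$ is spanned by the odd function $\tanh s$ and the even function $1-s\tanh s$. Both have modulus at least $1/2$ at $s=T$. Variation of constants gives a bound polynomial in $T$.
- On functions in $H^1(\mathbb R\times\mathbb S^1)$ with zero mean in $\vartheta$, the quadratic form of $-\mathbb L$ is nonnegative and is a compact perturbation of a coercive form. Its kernel is spanned by $\operatorname{sech}s\cos\vartheta$ and $\operatorname{sech}s\sin\vartheta$. These pair nondegenerately with $\rho^2\nabla\chi$, since $\chi$ is monotone. So the form is uniformly coercive under the constraint. The energy and Schauder estimates then bound $\phi$ and $\lambda$ polynomially in $T$.

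The contraction principle gives a solution with
$$\phi=\phi_0+\widetilde O(\varepsilon)\quad\text{in }C^{2,1/2}. \tag{5.2}$$
It depends smoothly on $(p,\eta)$, and differentiating the equation shows that it is tame. This defines $\mathcal N$ and proves (1).

The projection of $\mathcal N$ to $D_r(p)$ has degree zero. So $z$ may be replaced by $z-z_0$ in the integrals of $\Xi_p$ and $\partial_p\Xi_p$. With $h=\tau_0\operatorname{arccosh}(\rho/\tau_0)$, we obtain
$$\varepsilon^{-6}\int_{\mathcal N}\partial_p\Xi_p=-2\int h\,\nabla^2\chi\,dy+o(1)=2\int\nabla h\otimes\nabla\chi\,dy+o(1).$$
The last integral is a negative multiple of the identity, bounded away from zero. This proves (2).

**Step 3: the energy.** Over $|x|\le6K\varepsilon^3$, the annulus and the discs have area $O(\varepsilon^6)$. Over the rest of $D_r(p)$, their graph functions satisfy
$$\int\big(|\nabla u^{\mathcal N}_\pm|^2+|\nabla u^{\mathcal D}_\pm|^2\big)\lessapprox\varepsilon^6,\qquad\int|u^{\mathcal N}_\pm-u^{\mathcal D}_\pm|\lessapprox\varepsilon^7. \tag{5.3}$$
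Let $\mathcal A_0$ be the area for the metric $|dx|^2+dz^2$. The integrand of $\mathcal A-\mathcal A_0$ is $\widetilde O(\varepsilon)$. On graphs it is a uniformly Lipschitz function of $(x,u)$ plus $\widetilde O(\varepsilon|\nabla u|^2)$. By (5.3), replacing $\mathcal A$ by $\mathcal A_0$ changes $\mathcal R$ by $\widetilde O(\varepsilon^7)$.

By (5.1),
$$\mathcal A_0(\mathcal D_\pm)=\pi r^2+\frac{\varepsilon^6}2\int|\nabla w_\pm|^2+\widetilde O(\varepsilon^7).$$
For $\mathcal N$ we expand about the catenoid. The first variation is a boundary term, which vanishes because $\varphi_\pm$ have mean zero. Near the waist, $\phi=\widetilde O(\varepsilon)$. On the ends, the catenoid has slope $O(1/\rho)$, and by (5.2) its height changes by a function with gradient $\nabla[w_\pm(\varepsilon y)]+\widetilde O(\varepsilon/\rho)$. Therefore
$$\mathcal A_0(\mathcal N)=\mathcal A_0(\text{catenoid})+\frac{\varepsilon^6}2\sum_\pm\int|\nabla w_\pm|^2+\widetilde O(\varepsilon^7).$$
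The area of the catenoid differs from $\Theta(\gamma)$ by a constant. This proves (3).

**Step 4: the derivative.** When the boundary values vary, the constraint is preserved, so only the boundary terms in (2.1) remain. For our graphs, the density of the boundary term with respect to $\mu_p$ is $2\pi r\,\partial_{|x|}u+\widetilde O(\varepsilon^4)$. By (5.1) and (5.2), the densities of $\mathcal N$ and $\mathcal D_\pm$ differ by $\pm2\pi\tau+\widetilde O(\varepsilon^4)$. Since $\Theta'=2\pi\tau$, the function $\varepsilon^{-3}g_\pm(r\,\cdot)$ is tame and is $\widetilde O(\varepsilon)$ in $C^{1,1/2}$.

Next take $X=\partial_z$ in (2.1). The multiplier contributes nothing, because vertical translation preserves $\int_{\mathcal N}\Xi_p$. Hence
$$\int(g_++g_-)\,d\mu_p=\Big(\int_{\mathcal N}-\int_{\mathcal D_+}-\int_{\mathcal D_-}\Big)\big(\operatorname{div}_\Sigma\partial_z-H\,\partial_z\cdot\nu_\Sigma\big).$$
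Each integral is $r^2$ times a tame function. On graphs, the integrand with respect to $dx$ is a uniformly Lipschitz function of $(x,u)$ plus $O(|\nabla u|^2)$. By (5.3), the right side is $\widetilde O(\varepsilon^6)$. So $r^{-2}\int(g_++g_-)\,d\mu_p$ is tame and is $\widetilde O(\varepsilon^2)$.

Finally, the larger parameter set contains the unit neighbourhood of the set in Lemma 2.1. Along unit segments we have the interpolation inequality
$$\|f'\|_\infty\le C_m\|f\|_\infty^{1-1/m}\|f\|_{C^m}^{1/m}.$$
Applying it with $m=10$ to the two tame functions above proves (4). ∎
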